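\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Exp}{\operatorname{Exp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title{Harmonic maps from surfaces in every homotopy class for generic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we show that bubbling does not obstruct the existence of harmonic maps from generic surfaces of positive genus into generic closed simply connected manifolds of dimension at least five. Every homotopy class contains harmonic maps of arbitrarily large energy, and these can be taken to be smooth limits of $\varepsilon$-harmonic or of $\alpha$-harmonic maps. The maps are built from geodesic necks, which are reflected at minimal spheres by long rows of bubbles.
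\end{abstract}

\section{Introduction}

Let $(M^2,g)$ be a closed oriented surface and $(N^n,h)$ a closed Riemannian manifold. Harmonic maps are the critical points of the Dirichlet energy
\begin{equation*}
E[u]=\int_M|\nabla u|^2 .
\end{equation*}
The basic question about them, going back to Eells and Sampson \cite{ES}, is whether a given homotopy class contains one. To attack it Sacks and Uhlenbeck \cite{SU}, and later Lamm \cite{Lamm}, introduced the functionals
\begin{equation*}
E_\alpha[u]=\int_M(1+|\nabla u|^2)^\alpha,\qquad E_\varepsilon[u]=\int_M|\nabla u|^2+\varepsilon|\Delta u|^2,
\end{equation*}
where the second uses an isometric embedding of $N$ in Euclidean space. For $\alpha>1$ and $\varepsilon>0$ both have minimisers in every class. When $\pi_2(N)=0$ every class contains a harmonic map \cite{SU,Lemaire}. In general bubbles split off in the limit, and one only obtains representatives of the pieces.

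\begin{theorem}[\cite{SU}]\label{thm:SU}
If $N$ is closed and simply connected then $\pi_2(N)$ is generated by the classes of harmonic maps $\Sp\to N$.
\end{theorem}

The way in which the class is lost is now well understood. Chen and Tian \cite{CT} described limits of minimising sequences in terms of bubbles joined by geodesics. Li and Wang \cite{LW} computed the energy and the length of the necks for $\alpha$-harmonic maps, and Roberts \cite{Roberts} did so for $\varepsilon$-harmonic maps. See also \cite{Sharp,Roberts2} for the blow up of low energy maps into $\Sp$.

These results do not say whether the original class contains a harmonic map. Sometimes it does not. Eells and Wood \cite{EW} showed that there is no harmonic map of degree one from a torus to $\Sp$, and hence there is none in the corresponding class for a Riemannian product such as $\Sp\times\mathbb{S}^3$. There are existence theorems for special targets, for instance by twistor methods for $\mathbb{CP}^m$ \cite{EW2}. On domains of dimension at least three, each class has a harmonic representative for some domain metric \cite{EF}. We do not know of an earlier result, for any $N$ with $\pi_2(N)\neq0$, which represents all classes of maps from a surface of positive genus for a dense set of target metrics. Our main theorem does this.

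\begin{theorem}\label{thm:main}
Let $N$ be a closed simply connected manifold of dimension $n\geq5$. There is an open and dense set of smooth metrics $h$ on $N$ with the following property. Let $M$ be any closed oriented surface of positive genus. Then for a residual set of smooth metrics $g$ on $M$, every homotopy class of maps $M\to N$ contains harmonic maps of arbitrarily large energy. Each single class contains a harmonic map for an open and dense set of $g$.
\end{theorem}

By \cite{EW} the theorem is false for $n=2$, and for $n\geq 5$ it is false without a restriction on $h$. The maps we find are not minimisers, but the approximate functionals still detect them.

\begin{corollary}\label{cor:eps}
Under the set-up of Theorem \ref{thm:main}, the residual set can be chosen so that the following holds for every homotopy class and every $\Lambda>0$. For all small $\varepsilon$ the class contains an $\varepsilon$-harmonic map $u_\varepsilon$, and every sequence $\varepsilon_j\to0$ has a subsequence along which $u_{\varepsilon_j}$ converges in $C^\infty(M,N)$ to a harmonic map of energy at least $\Lambda$. The same is true for $\alpha$-harmonic maps as $\alpha\to1$.
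\end{corollary}

\vspace{5mm}

We now describe the maps. In \cite{LW,Roberts} a geodesic neck around a bubble is sustained by the extra term which the approximation adds to the Pohozaev identity. For harmonic maps this term is absent and there are no such necks \cite{Parker}. A neck around a non-contractible curve, however, can be sustained by the Hopf differential. We show that such a neck can turn a corner at a minimal sphere, if many copies of the sphere are attached in a row around it.

Call a harmonic sphere $S:\Sp\to N$ \emph{non-degenerate} if it is an immersion and all its Jacobi fields come from conformal vector fields on $\Sp$. A \emph{polygon} on spheres $S_1,\dots,S_k$, which need not be distinct, is a curve $\gamma:\R/\Z\to N$ of constant non-zero speed, together with times $x_1<\dots<x_k<x_1+1$ and points $p_i\in\Sp$, such that
\begin{enumerate}
\item $\gamma(x_i)=S_i(p_i)$, and $\gamma$ is a geodesic between these times,
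\item the jump $F_i=v_i^+-v_i^-$ of the one-sided velocities at $x_i$ is normal to $S_i$ at $p_i$.
\end{enumerate}
It is \emph{oblique} if at each vertex both $F_i$ and the common tangential part of $v_i^\pm$ are non-zero.

Polygons correspond to critical points of $\mathcal L=\sum_i(\int_0^1|\gamma_i'|^2)^{1/2}$ on the manifold of points $p_i$ and non-constant paths $\gamma_i$ from $S_i(p_i)$ to $S_{i+1}(p_{i+1})$. We call a polygon \emph{non-degenerate} if it is so as a critical point. A Jacobi field of an oblique polygon is a Jacobi field $\xi$ along each side which satisfies the linearised conditions at each vertex. These say that there are $X\in TS$ and $\sigma\in\R$ such that, for all $Y\in TS$,
\begin{equation}\label{eq:T}
\xi^\pm=X+\sigma v^\pm,\qquad \la\xi'^+,v^+\ra=\la\xi'^-,v^-\ra,\qquad \la\xi'^+-\xi'^-,Y\ra+\la F,\II(X,Y)\ra=0 .
\end{equation}
Here $\II$ is the second fundamental form of the sphere. An oblique polygon is non-degenerate exactly when its only Jacobi fields are the multiples of $\gamma'$.

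\begin{theorem}\label{thm:glue}
Let $(N^n,h)$ be closed with $n\geq3$. Suppose there is a non-degenerate oblique polygon on non-degenerate harmonic spheres $S_1,\dots,S_k$, with $k\geq2$. Let $M$ have positive genus, and let $d_1,\dots,d_k\in\Z$ and $\Lambda>0$. Then for an open and dense set of metrics $g$ there are an integer $\kappa$ and a harmonic map $u:(M,g)\to(N,h)$ with $E[u]>\Lambda$ and
\begin{equation*}
u_*[M]=\sum_{i=1}^k(\kappa+d_i)[S_i]\in H_2(N;\Z).
\end{equation*}
\end{theorem}

Theorem \ref{thm:main} follows by visiting each generator of $\pi_2(N)$ twice with opposite orientations, so that $\kappa$ cancels. We use $n\geq5$ only to find the polygon. We do not settle the case $n=4$, the case $M=\Sp$, or whether the restriction on $g$ can be removed.

Several of our ideas have earlier forms. Placing many small necks along curves and modelling them by Green's functions comes from the doubling constructions for minimal surfaces, see Kapouleas \cite{Kap}. The relation which fixes the size of our bubbles is a balancing condition of the kind found by Yin \cite{Yin}. Reflection at submanifolds of higher codimension appears in Bolotin's degenerate billiards \cite{Bol}.

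\vspace{5mm}

We write $\T(u)$ for the tension field, $J_u$ for the linearisation of $-\T$, and $q(u)=\la u_z,u_z\ra dz^2$ for the Hopf differential. Inner products are extended complex bilinearly. Most objects depend on a parameter $\lambda\to0$, and we set $L=\log(1/\lambda)$. A sequence is \emph{moderate} if each of its $C^j$ norms is bounded by some power of $1/\lambda$. It is \emph{negligible} if each is $O(\lambda^A)$ for all $A$. By interpolation, a moderate sequence is negligible as soon as its $L^2$ norm is.

\section{Proof of the existence of rows of bubbles}\label{sec:rows}

We first fix some notation. Let $S:\C\cup\{\infty\}\to N$ be a non-degenerate harmonic sphere. For $p$ near $0$ take normal coordinates $\Psi_p$ at $S(p)$, smooth in $p$. Write $\R^n=\C\times\R^{n-2}$, and arrange that $dS_p$ is a positive multiple $\rho(p)$ of the inclusion of $\C$. For $a\in\C\setminus\{0\}$ put $S_{p,a}(w)=S(p+aw/\rho(p))$, which equals $aw+O(|w|^2)$ in these coordinates.

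Give the $w$-sphere a conformal metric which is flat near $0$, and let $\varrho=\min\{|w|,1\}$. Let $J$ be the Jacobi operator of $S_{p,a}$. Choose a map $\Exp$ from a neighbourhood of the zero section of $S_{p,a}^*TN$ to $N$ which agrees with $\exp$ to first order, and which is addition in the coordinates $\Psi_p$ for $w$ near $0$. Then
\begin{equation}\label{eq:semilinear}
(d\Exp_\nu)^{-1}\T(\Exp\nu)=-J\nu+Q(\nu),
\end{equation}
where $Q$ is a smooth function of $(w,\nu,\nabla\nu)$ vanishing to second order at $(\nu,\nabla\nu)=0$.

The kernel of $J$ is tangential. So for $F\in\R^{n-2}$ we can solve $J\mathcal G_F=2\pi F\delta_0$, and
\begin{equation}\label{eq:green}
\mathcal G_F=-F\log|w|+\mathsf MF+O(|w||\log|w||)
\end{equation}
for a matrix $\mathsf M=\mathsf M(p,a)$. Let $K_1,\dots,K_4$ be a basis of the Jacobi fields vanishing at $0$. They come from the complex multiples of $w\partial_w$ and $w^2\partial_w$. Fix cut-off functions $\chi_0\not\equiv0$ and $\chi_1$ with disjoint supports, where $\chi_1$ is supported near $0$ and equals $1$ in a smaller neighbourhood. All these choices can be made smoothly in $(p,a)$.

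A \emph{vertex datum} consists of $p$, $v\in\C\setminus\{0\}$ and $m,F\in\R^{n-2}$ with $F\neq0$ and $\la m,F\ra=0$. It describes an oblique vertex with $v^\pm=v+m\pm F/2$. On the cylinder $\zeta=s+i\tau$, $\tau\in\R/2\pi\Z$, our model is
\begin{equation*}
\bu_0=(v+m)s+\frac a2\coth\frac\zeta2+F\log\Big|2\sinh\frac\zeta2\Big| .
\end{equation*}
It is harmonic for $\zeta\neq0$. For arbitrary $a$ and $m$ we have
\begin{equation}\label{eq:modelhopf}
\la\partial\bu_0,\partial\bu_0\ra=\text{const}+\frac{\la m,F\ra}4\coth\frac\zeta2+\frac{|F|^2-2a\bar v}{16\sinh^2(\zeta/2)} .
\end{equation}
So for a vertex datum we take $a=|F|^2/(2\bar v)$. Put $\ba=\frac a2(e_1-ie_2)$, so that $a/\zeta$, viewed as a vector in $\R^n$, is $2\Re(\ba/\zeta)$. Then
\begin{equation}\label{eq:iso}
\la\ba,\ba\ra=0,\qquad\la\ba,\partial\bu_0\ra=|F|^2/8 .
\end{equation}

\begin{lemma}\label{lem:row}
Fix a vertex datum and let $r>0$ be small. For all nearby data and all small $\lambda$ there are a map $U:\{|s|\leq r/\lambda\}\to N$ and geodesics $\gamma_\pm$ of equal speed with the following properties.
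\begin{enumerate}
\item $U$ is moderate as a function of $\zeta$ and the datum, and $\T(U)=O(e^{-r/\lambda})$ in every $C^j$.
\item For $|\zeta|\geq1/4$ and $|s|\leq L^2$,
\begin{equation*}
\lambda^{-1}\Psi_p^{-1}U=\bu_0+LF+\mathsf MF+O(\lambda^{4/5})
\end{equation*}
in $C^2$, and this may be differentiated once in the datum.
\item For $|\zeta|\leq2$ we have $U=\Exp\nu$ at $w=\lambda/\zeta$, with $|\nu|+|\nabla\nu|\leq C\lambda/\varrho$. Here the parameter of $S_{p,a}$ is $a=|F|^2/(2\bar v)+O(\lambda^{4/5})$.
\item $(\gamma_\pm(0),\gamma_\pm'(0))=(S(p),v^\pm)+O(\lambda^{4/5})$ in $C^1$ as functions of the datum.
\item For $3\leq\pm s\leq r/\lambda$ we have $U=\exp_{\gamma_\pm(\lambda s)}V$, where $V$ and all its derivatives are $O(\lambda e^{-|s|})$. In a parallel frame, and with first derivatives,
\begin{equation}\label{eq:tail}
\lambda^{-1}V=\Re(A_\pm e^{\mp\zeta})+O(\lambda^{3/4}e^{-|s|}+e^{-3|s|/2}),\qquad A_\pm=\pm2\ba-F .
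\end{equation}
In particular $\la A_\pm,A_\pm\ra=|F|^2\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin by leaving $a$ and $m$ free, and solve the equation on $|s|<4r/\lambda$ up to four multipliers.

If $|f|\leq\varrho^{-17/8}$ we can solve $J\nu_1=f+\sum\mu_i\chi_0K_i$ for $w\neq0$, linearly in $f$, with $|\mu|\leq C$ and
\begin{equation*}
\|\nu_1\|:=\sup\varrho^{1/8}(|\nu_1|+\varrho|\nabla\nu_1|+\varrho^2|\Delta\nu_1|)\leq C .
\end{equation*}
Indeed, separation of variables inverts the flat Laplacian near $0$ with these weights. The remaining error is in $L^{3/2}$, so it can be removed on the closed sphere modulo $\ker J$. The two directions of $\ker J$ which do not vanish at $0$ are absorbed by tangential multiples of $\chi_1\log|w|$.

On the cylinder we solve $\Delta\psi=f$ as follows. We integrate the $\tau$-mean twice from $s=0$, take the decaying solution in the other Fourier modes, and subtract the value at $\zeta=0$. This gives
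\begin{equation}\label{eq:cyl}
|\nabla\psi|(s,\tau)\leq C\sup|f|+C\int_{|s'|\leq|s|}\sup_\tau|f|\,ds' .
\end{equation}

Suppose we are given $\nu_1$, and a function $\psi$ which is harmonic for $|\zeta|<1$ with $\psi(0)=0$. Let $H=\bu_0+\psi-a/\zeta-F\log|\zeta|$. This is harmonic on the unit disc and $H(0)=0$. For $|\zeta|\leq1$ define $U=\Exp\nu$ at $w=\lambda/\zeta$, where
\begin{equation*}
\nu=\lambda\mathcal G_F+\lambda\chi_1(w)H(\lambda/w)+\nu_1 .
\end{equation*}
Near $|\zeta|=1$ this reads $U=\Psi_p(\lambda\bu)$ with
\begin{equation*}
\bu=\bu_0+LF+\mathsf MF+\psi+\chi\be,\qquad \be=\frac{S_{p,a}-aw+\nu_1}\lambda+\mathcal G_F+F\log|w|-\mathsf MF .
\end{equation*}
Here $\chi$ is a cut-off with $\chi=1$ for $|\zeta|\leq3/2$ and $\chi=0$ for $|\zeta|\geq2$. We use this second formula to define $U$ for $|\zeta|\geq1$. With $\Gamma$ the Christoffel symbols, the equations to be solved are
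\begin{align*}
J\nu_1&=1_{\{|w|>\lambda\}}\big(Q(\nu)-J(\lambda\chi_1H(\lambda/w))\big)+\textstyle\sum\mu_i\chi_0K_i,\\
\Delta\psi&=-1_{\{|\zeta|>1,\ |s|<4r/\lambda\}}\big(\Delta(\chi\be)+\lambda\Gamma(\lambda\bu)(\nabla\bu,\nabla\bu)\big).
\end{align*}

Assume $\|\nu_1\|\leq C_0\lambda^2$ and $|\nabla\psi|\leq1$. Then $|\nu|+|\nabla\nu|\leq C\lambda/\varrho$, and the bracket in the first equation is at most $C\lambda^2/\varrho^2$, with $C$ independent of $C_0$ for small $\lambda$. On $1\leq|\zeta|\leq2$ the quantities $\be$, $\nabla\be$ and $\Delta\be$ are $O(\lambda^{7/8})$. By \eqref{eq:cyl} the new $\psi$ therefore satisfies
\begin{equation}\label{eq:psi}
|\nabla\psi|\leq C(\lambda^{7/8}+\lambda|s|).
\end{equation}
So for large $C_0$ and small $r$ the iteration preserves our assumptions. The same estimates, applied to differences, show that its Lipschitz constant for the norm $\lambda^{-3/2}\|\nu_1\|+\sup|\nabla\psi|$ is at most $C(r+\lambda^{3/8})$.

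We obtain a fixed point which depends smoothly on the parameters. Its derivatives in the parameters are bounded in this norm, and inserting this in the differentiated equations gives the bounds $C\lambda^2$ and \eqref{eq:psi} for them as well. The map $U$ is $C^1$ and satisfies
\begin{equation}\label{eq:mult}
\T(U)=-d\Exp_\nu\big(\textstyle\sum\mu_i\chi_0K_i\big).
\end{equation}
It is therefore smooth and moderate.

Next we study the ends, taking $s\geq3$. There $U$ is harmonic and $|\nabla U|\leq C\lambda$. The Bochner and Poincar\'e inequalities show that $\Theta(s)=\|U_\tau(s,\cdot)\|_{L^2}$ satisfies $\Theta''\geq(1-C\lambda^2)\Theta$. Hence $U_\tau$ and its derivatives are $O(\lambda e^{-s})$ for $s\leq2r/\lambda$.

Let $\gamma_+(\lambda s)$ be the geodesic with the position and velocity of $U(\cdot,0)$ at $s=2r/\lambda$. Integrating $\nabla_sU_s=-\nabla_\tau U_\tau$ backwards gives $V=O(\lambda e^{-s})$ with all derivatives. In a parallel frame we then have $\Delta V=O(\lambda^3e^{-s}+\lambda^2e^{-2s})$. We solve this by Fourier series and compare with $\bu_0$ at $s=3$, which gives \eqref{eq:tail}. Comparing at $s=L^2$, where $V$ is negligible, gives the fourth statement with error $O(\lambda^{5/6})$. The other end is identical.

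Finally we impose the equations $\oint_{|\zeta|=1}\zeta\la U_\zeta,U_\zeta\ra d\zeta=0$ and $|\gamma_+'|=|\gamma_-'|$. By \eqref{eq:modelhopf} they are, after normalisation, within $O(\lambda^{5/6})$ in $C^1$ of the equations $2a\bar v=|F|^2$ and $\la m,F\ra=0$. So they can be solved by changing $a$, and the component of $m$ along $F$, by $O(\lambda^{5/6})$.

Moving the contour to $s=\pm2r/\lambda$ now shows that $\oint_{|\zeta|=1}\la U_\zeta,U_\zeta\ra d\zeta=O(e^{-2r/\lambda})$. Test \eqref{eq:mult} on $|\zeta|\leq1$ with $dU(Z)$, where $Z$ runs through the complex multiples of $w\partial_w=-\zeta\partial_\zeta$ and $w^2\partial_w=-\lambda\partial_\zeta$. By the Pohozaev identity the left side is a combination of these two contour integrals. The matrix on the right converges to an invertible Gram matrix. Thus $\mu=O(e^{-2r/\lambda})$, which completes the proof.
\end{proof}

\section{Proof of the linear estimate}

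Fix $\ell>0$ and $d=r/10$. Let $\lambda=\ell/(2\pi\kappa)$ for a sequence of integers $\kappa\to\infty$, and take maps $U$ from Lemma \ref{lem:row} whose vertex data converge. In the coordinates $x+iy=\lambda\zeta$ they define maps of $\{|x|\leq d/2\}\times\R/\ell\Z$, each with a row of $\kappa$ bubbles. Throughout this section, equations and inequalities hold up to negligible additive terms.

\begin{lemma}\label{lem:linear}
Let $\xi$ be a moderate vector field along the row with $J_U\xi$ negligible. Let $I$ be its $L^2(dx\,dy)$ norm on $d/8\leq|x|\leq d/2$.
\begin{enumerate}
\item We have $|\xi|\leq CI$ for $\lambda L^2\leq|x|\leq d/4$.
\item If $I$ is negligible then $\xi$ is a moderate multiple of $U_\tau$ for $|x|\leq d/4$.
\item If $I$ is bounded then every subsequential limit of $\xi$ on $0<|x|<d/4$ is smooth up to $x=0$ from both sides, and satisfies \eqref{eq:T} for each $y$.
\end{enumerate}
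\end{lemma}

We complexify $\xi$ and start with its behaviour near one bubble. Linearising the holomorphy of the Hopf differential shows that
\begin{equation}\label{eq:linhopf}
\bar\partial\la\nabla_\zeta\xi,U_\zeta\ra=0,\qquad\partial\la\nabla_{\bar\zeta}\xi,U_{\bar\zeta}\ra=0 .
\end{equation}
Also, by conformal invariance, $J_U(fU_\zeta)=J_U(\bar fU_{\bar\zeta})=0$ whenever $f$ is moderate and holomorphic.

\begin{lemma}\label{lem:inner}
Let $\xi$ be moderate on $|\zeta|\leq2$ with $J_U\xi$ negligible. Choose the moderate constants $c,c',\tilde c,\tilde c'$ so that
\begin{equation*}
\xi_1=\xi-\lambda^{-1}\big((c+c'\zeta)U_\zeta+(\tilde c+\tilde c'\bar\zeta)U_{\bar\zeta}\big),
\end{equation*}
pulled back by $d\Exp_\nu$, is orthogonal to $\chi_0K_1,\dots,\chi_0K_4$. Let $\cN_1$ be the $C^1$ norm of $\xi_1$ on $1/2\leq|\zeta|\leq2$. Then $|\xi_1|\leq CL\cN_1$ for $|\zeta|\leq1$. In the coordinates $\Psi_p$,
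\begin{equation}\label{eq:inner}
\xi_1=P_1+\phi\log|\zeta|+H_1+O(\lambda^{4/5}\cN_1)\quad\text{in }C^1(3/4\leq|\zeta|\leq5/4),
\end{equation}
where $P_1$ is constant, $\phi$ is a constant normal vector, and $H_1$ is harmonic on $|\zeta|<3/2$ with $H_1(0)=0$. Moreover
\begin{gather}
P_1^\perp=L\phi+O(|\phi|),\label{eq:match}\\
|\la\partial H_1(0),\ba\ra|+|\la\bar\partial H_1(0),\bar\ba\ra|\leq C(|\phi|+\lambda^{4/5}\cN_1).\label{eq:poho}
\end{gather}
\end{lemma}

\begin{proof}
We work on the $w$-sphere. By \eqref{eq:semilinear} and Lemma \ref{lem:row},
\begin{equation*}
|J\xi_1|\leq C(\lambda/\varrho)(|\xi_1|+|\nabla\xi_1|).
\end{equation*}
Let $\chi$ be the cut-off from the previous proof, and let $\mathcal P$ be the logarithmic potential in the $w$-plane of $[\Delta,\chi]\xi_1$. For $|\zeta|<3/2$ it has the form $-\phi_0\log|w|+H_1(\lambda/w)$, where $H_1(0)=0$ and both $\phi_0$ and $H_1$ are of size $O(\cN_1)$.

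Write $\chi\xi_1=\chi_1\mathcal P+\xi_2$, and put $b_0=16/15$. The $L^{b_0}$ norms of $\lambda\varrho^{-2}$ on $|w|>\lambda$ and of $\varrho^{-1}$ on $|w|<\lambda$ are $O(\lambda^{7/8})$. The $L^2$ norm of $\lambda/\varrho$ on $|w|>\lambda/2$ is $O(\lambda L)$. With the Sobolev inequality this gives
\begin{equation}\label{eq:xi2}
J(\xi_2-\chi_1\phi_0\log|w|)=2\pi\phi_0\delta_0+f,\qquad\|f\|_{L^{b_0}}\leq C\lambda^{7/8}(\cN_1+\|\xi_2\|_{W^{2,b_0}}).
\end{equation}
An element of $\ker J$ is determined by its value at $0$ and its products with the $\chi_0K_i$. For $\xi_2$ these products vanish, and $|\xi_2|\leq CL\cN_1$ on $|w|=\lambda$. Since $W^{2,b_0}\subset C^0$, the elliptic estimate for $J$ gives $\|\xi_2\|_{W^{2,b_0}}\leq CL\cN_1$. This proves the bound on $|\xi_1|$.

Testing \eqref{eq:xi2} with $\ker J$ shows that the tangential part of $\phi_0$ is $O(\lambda^{7/8}L\cN_1)$. Let $\phi$ be its normal part. Then, where $|w|$ is comparable to $\lambda$,
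\begin{equation*}
\xi_2-\phi_0\log|w|=\mathcal G_\phi+K+O(\lambda^{7/8}L^2\cN_1),
\end{equation*}
with $K\in\ker J$ of size $O(L\cN_1)$. By \eqref{eq:green} this is \eqref{eq:inner} in $C^0$, with $P_1=L\phi+\mathsf M\phi+K(0)$. Interior estimates improve it to $C^1$. As $K(0)$ is tangential we have \eqref{eq:match}.

Finally, \eqref{eq:linhopf} gives $\oint_{|\zeta|=1}\zeta\la\nabla_\zeta\xi_1,U_\zeta\ra d\zeta=0$. Inserting \eqref{eq:inner} and $\bu_0$, we find $\la\partial H_1(0),\ba\ra=\frac14\la\phi,F\ra+O(\lambda^{4/5}\cN_1)$. The conjugate identity gives the rest of \eqref{eq:poho}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:linear}]
Decompose $\xi$ into $\kappa$ components satisfying $\xi(\zeta+2\pi i)=e^{2\pi i\theta}\xi(\zeta)$, with $\theta\in\kappa^{-1}\Z$ and $|\theta|\leq1/2$. We treat one component at a time, uniformly in $\theta$, and still call it $\xi$. By conjugation we may assume $\theta\geq0$. Let $\eta_0>0$ be a small constant.

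\medskip
\emph{Step 1: components with $\theta\geq\lambda^{\eta_0}$ are negligible.} Let
\begin{equation*}
\cN=|c|+|c'|+|\tilde c|+|\tilde c'|+\sup e^{-\theta|s|/2}(|\xi|+|\nabla\xi|),
\end{equation*}
with the supremum over $|\tau|\leq\pi$, $|\zeta|\geq1/2$. In this step ``small'' means $O(\theta^{-C}\lambda^{4/5}\cN)$ with $C$ absolute.

Let $\xi_*$ be the decaying harmonic function with multiplier $e^{2\pi i\theta}$ whose singular part at $0$ is that of
\begin{equation*}
\phi\log|\zeta|+(c+c'\zeta)\partial\bu_0+(\tilde c+\tilde c'\bar\zeta)\bar\partial\bu_0 .
\end{equation*}
Away from the bubble $|\Delta\xi|\leq C\lambda(|\xi|+|\nabla\xi|)$ in coordinates. By \eqref{eq:inner} we can therefore extend $\xi-\xi_*$ over the unit disc so that its Laplacian is $O(\lambda^{4/5}e^{\theta|s|/2}\cN)$ everywhere. All its frequencies have size at least $\theta$, and the weight makes the values at $|x|=d/2$ negligible. Hence $e^{-\theta|s|/2}(\xi-\xi_*)$ is small in $C^1$.

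We now compute with $\xi_*$, omitting small terms. Its tangential part is $\ba f_1+\bar\ba\bar f_2$ with $f_1,f_2$ meromorphic, so $\la\partial\xi_*,\ba\ra=0$. By \eqref{eq:iso} this reads $\la\partial H_1(0),\ba\ra+c'|F|^2/8=0$. With \eqref{eq:poho} and the conjugate argument we get $|c'|+|\tilde c'|\leq C|\phi|$.

The normal part is $\xi_*^\perp=\phi G+F(c\,\partial G+\tilde c\,\bar\partial G)$, where
\begin{equation*}
G=-\sum_{j\in\Z}\frac{e^{i(j+\theta)\tau-|j+\theta||s|}}{2|j+\theta|},\qquad
2\partial G=\frac{e^{\theta\zeta}}{e^\zeta-1}=\frac1\zeta+\Big(\theta-\frac12\Big)+\Big(\theta^2-\theta+\frac16\Big)\frac\zeta2+\dots
\end{equation*}
The formula for $\bar\partial G$ is the same with $\bar\zeta$ and $1-\theta$ in place of $\zeta$ and $\theta$. The value of $G-\log|\zeta|$ at $0$ is $-1/(2\theta)+O(1)$.

By \eqref{eq:linhopf} the residue of $\la\partial\xi_*,\partial\bu_0\ra$ vanishes. By \eqref{eq:iso} the tangential part is a derivative and contributes nothing. Since $\partial\bu_0^\perp=F/(2\zeta)+m/2+F\zeta/24+\dots$, this identity and its conjugate give
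\begin{equation*}
c=\frac{2\la m,\phi\ra+(2\theta-1)\la F,\phi\ra}{|F|^2\theta(1-\theta)},\qquad
\tilde c=\frac{2\la m,\phi\ra-(2\theta-1)\la F,\phi\ra}{|F|^2\theta(1-\theta)} .
\end{equation*}
Comparing constant terms at $\zeta=0$, we find
\begin{align*}
P_1^\perp&=-\frac\phi{2\theta}+\frac{2\theta-1}4(c-\tilde c)F-\frac{c+\tilde c}2m+O(|\phi|)\\
&=-\frac1{2\theta}\Big(\phi-\frac{\la F,\phi\ra}{|F|^2}F\Big)-\frac{2\la m,\phi\ra m}{|F|^2\theta(1-\theta)}+O(|\phi|).
\end{align*}
The two explicit terms form a non-positive symmetric matrix applied to $\phi$. On the other hand \eqref{eq:match} says that $P_1^\perp=L\phi+O(|\phi|)$. As $L\to\infty$, it follows that $\phi$ is small. Then so are the four constants and $\xi_*$, and hence $\cN$ is small.

For $\eta_0$ small enough this means that $\cN$ is negligible. By Lemma \ref{lem:inner}, $\xi$ is then negligible for $|s|\leq3$. For $|s|\geq3$ the function $\Theta=\|\xi(s,\cdot)\|_{L^2}^2$ satisfies $\Theta''\geq\theta^2\Theta$. So $\xi$ is negligible for $|x|\leq d/4$.

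\medskip
\emph{Step 2: the vertex conditions for $\theta<\lambda^{\eta_0}$.} Put $\delta=\lambda+\theta$. In this step we write $v^\pm$ for $\gamma_\pm'(0)$, and use square brackets for the jump from $-$ to $+$.

For $|s|\geq L^2/2$ the map $U$ differs negligibly from $\gamma_\pm(\lambda s)$, so the Fourier modes of $\xi$ decouple. By the maximum principle the modes $e^{i(j+\theta)\tau}$ with $j\neq0$ are negligible for $L^2\leq|s|\leq d/(3\lambda)$. The remaining mode $e^{i\theta\tau}\xi^\pm(s)$ satisfies
\begin{equation}\label{eq:ode}
\nabla_s^2\xi^\pm=\theta^2\xi^\pm-\lambda^2R(\xi^\pm,\gamma_\pm')\gamma_\pm' .
\end{equation}
Continue it by this equation from $s=\pm L^2$ to $s=0$, and set
\begin{equation*}
\xi^\pm=\xi^\pm(0),\qquad\dot\xi^\pm=\delta^{-1}\nabla_s\xi^\pm(0),\qquad D=\sum_\pm\big(|\xi^\pm|+|\dot\xi^\pm|\big) .
\end{equation*}
We claim that for some $\sigma$, some tangential $X$ and all tangential unit vectors $Y$,
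\begin{equation}\label{eq:approxT}
\xi^\pm=X+\sigma v^\pm+o(D),\qquad[\la\dot\xi,v\ra]=0,\qquad[\la\dot\xi,Y\ra]+\frac\lambda\delta\la F,\II(X,Y)\ra=o(D).
\end{equation}

By \eqref{eq:linhopf}, the coefficient of $e^{\theta\zeta}$ in $\la\nabla_\zeta\xi,U_\zeta\ra$ is the same on both sides of the row. So is the coefficient of $e^{-\theta\bar\zeta}$ in the conjugate quantity. This gives the second part of the claim, and also
\begin{equation}\label{eq:value}
[\la\xi,v\ra]=0\qquad\text{if }\theta\neq0 .
\end{equation}

On $|s|\leq L^2$ consider the Jacobi field
\begin{equation*}
\xi_0=\xi-\lambda^{-1}(c_0e^{\theta\zeta}U_\zeta+\tilde c_0e^{-\theta\bar\zeta}U_{\bar\zeta}).
\end{equation*}
Choose $c_0,\tilde c_0$ so that Lemma \ref{lem:inner}, applied to $\xi_0$, has $c=\tilde c=0$. From now on the notation of that lemma refers to $\xi_0$. Put $\sigma=(c_0+\tilde c_0)/2$ and $b=\theta(c_0-\tilde c_0)/2$. At $s=0$ the slow mode of $\xi_0$ has value $\xi^\pm-\sigma v^\pm$ and derivative $\delta\dot\xi^\pm-bv^\pm$. Let
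\begin{equation*}
\cN=D+|\sigma|+|b|+|c'|+|\tilde c'|+\|\xi_0\|_{C^1(\Omega)},\qquad\Omega=\{|s|\leq L^2,\ |\tau|\leq\pi,\ |\zeta|\geq1/2\}.
\end{equation*}

The function $e^{-i\theta\tau}\xi_0$ is periodic, its Laplacian on $\Omega$ is $O(\delta\cN)$, and its non-constant modes are negligible at $|s|=L^2$. Near the bubble it is described by \eqref{eq:inner}. Any power of $L$ is dominated by any negative power of $\delta$. So there are constant vectors $P,P'$ such that, in $C^1(\Omega)$,
\begin{equation}\label{eq:cell}
\xi_0=P+P's+\phi\log\Big|2\sinh\frac\zeta2\Big|-\frac{c'\ba}2\coth\frac\zeta2-\frac{\tilde c'\bar\ba}2\coth\frac{\bar\zeta}2+O(\delta^{3/4}\cN).
\end{equation}
Comparing derivatives at the two ends gives
\begin{equation*}
\phi=-bF+O(\delta^{3/4}\cN),\qquad P'=O(|b|+\delta^{3/4}\cN).
\end{equation*}
As in Step 1, \eqref{eq:iso} and \eqref{eq:poho} now give $|c'|+|\tilde c'|\leq C(|b|+\delta^{3/4}\cN)$. Comparing values at the ends, and using \eqref{eq:match}, we obtain
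\begin{equation}\label{eq:P}
\xi^\pm-\sigma v^\pm=P+O(|b|+\delta^{2/3}\cN),\qquad P^\perp=-LbF+O(|b|+\delta^{2/3}\cN).
\end{equation}

If $\theta=0$ then $b=0$. If $\theta\neq0$ then \eqref{eq:value}, the equality $|v^+|=|v^-|$ and the first part of \eqref{eq:P} give $\la P,F\ra=O(|b|+\delta^{2/3}\cN)$. So in both cases $L|b|\leq C\delta^{2/3}\cN$. Let $X$ be the tangential part of $P$. Then $\xi^\pm=X+\sigma v^\pm+O(\delta^{2/3}\cN)$, and $\xi_0=X+O(\delta^{1/2}\cN)$ in $C^1(\Omega)$. Since $F\neq0$, it follows that
\begin{equation}\label{eq:ND}
\cN\leq CD .
\end{equation}
This proves the first part of \eqref{eq:approxT}.

For the third part let $K$ be the derivative of $U$ as $S(p)$ moves in the direction $Y$, with $v,m,F$ fixed. It is periodic and $J_UK$ is negligible. By Lemma \ref{lem:row} we have $K=Y+O(\lambda^{3/4})$ in $C^1(\Omega)$. As $F$ remains normal along the variation, the fourth statement of that lemma shows that the $x$-derivatives of $K$ on the two sides are bounded and satisfy
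\begin{equation*}
\la[\nabla_xK],X\ra=-\la F,\II(X,Y)\ra+o(D).
\end{equation*}
Apply Green's identity to $\xi_0$ and $K$ on $|s|\leq L^2$, $|\tau|\leq\pi$. The sides $\tau=\pm\pi$ cancel up to the factor $e^{2\pi i\theta}-1$, so they contribute $O(\theta L^2\delta^{1/2}D)$. By \eqref{eq:ode}, moving the Wronskians of the slow modes from $s=\pm L^2$ to $s=0$ costs $O(\theta^2L^2D)$. Thus
\begin{equation*}
\delta[\la\dot\xi,K\ra]-b[\la v,K\ra]-\lambda[\la\xi-\sigma v,\nabla_xK\ra]=o(\delta D).
\end{equation*}
Here $[\la v,K\ra]=O(\lambda^{3/4})$ because $\la F,Y\ra=0$. The middle term is therefore $o(\delta D)$, and the claim follows.

\medskip
\emph{Step 3: summing the components.} When $\theta/\lambda$ is bounded, \eqref{eq:ode} gives $D\leq CI$. When $\theta/\lambda$ is large, the growing solutions of \eqref{eq:ode} are controlled by their values near $|x|=d/3$. This gives, for some $c_1>0$,
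\begin{equation*}
\dot\xi^\pm=\mp\xi^\pm+O(\lambda D/\theta)+O(e^{-c_1\theta/\lambda}I).
\end{equation*}
On the other hand \eqref{eq:approxT} gives $[\la\dot\xi,\bar\xi\ra]=(O(\lambda/\theta)+o(1))D^2$. Together these imply $D\leq Ce^{-c_1\theta/\lambda}I$.

After decreasing $c_1$, the same bound holds for the component on $\lambda L^2\leq|x|\leq d/4$. Since $\theta/\lambda\in(2\pi/\ell)\Z$, we can sum to get the first statement, and also the smoothness of limits. For fixed $\theta/\lambda$ the conditions \eqref{eq:approxT} converge to \eqref{eq:T}, which gives the third statement.

If $I$ is negligible then so are $D$, $\sigma$, $b$ and $\xi_0$, by \eqref{eq:ND} and Lemma \ref{lem:inner}. For $\theta\neq0$ we have $\theta\geq1/\kappa$, so $c_0$ and $\tilde c_0$ are negligible too. For $\theta=0$ what remains is a multiple of $U_\tau$.
\end{proof}

\section{Proof of the gluing result}

Let $\gamma$ be the polygon in Theorem \ref{thm:glue}. Choose $r$ so that Lemma \ref{lem:row} applies at every vertex and the vertex times are more than $2r$ apart. Put $d=r/10$, shift the parameter so that $x_1=d$, and set $x_*=x_k+d<1$.

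We will use a holomorphic one-form $\omega=dx+i\,dy$ on $M$ for which $x$ is a map $M\to\R/\Z$. Then $\gamma(x-t)$ is harmonic away from the curves $\{x=x_i+t\}$. Call $\omega$ \emph{non-resonant} at $t$ if the only $W^{1,2}$ Jacobi fields on the complement of these curves which satisfy \eqref{eq:T} along them are the multiples of $\gamma'$.

\begin{lemma}\label{lem:domain}
For a dense set of conformal structures on $M$ there are such an $\omega$, with simple zeros, and an $\eta\in(0,d/4)$ with the following properties.
\begin{enumerate}
\item The set $\mathcal C=\{0<x<x_*\}$ is a single flat cylinder, of circumference $\ell$ say.
\item If the genus is at least two, each of the levels $x=0$ and $x=x_*$ contains exactly one zero of $\omega$. It is a figure eight, and the lengths of its loops are irrational multiples of $\ell$.
\item $\omega$ is non-resonant for $|t|\leq\eta$.
\end{enumerate}
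\end{lemma}

\begin{proof}
On a torus the first property is immediate. In higher genus we use the result of Kontsevich and Zorich \cite{KZ} that one-forms whose vertical foliation consists of a single cylinder of closed leaves are dense in every stratum.

Approximate by such forms a form with simple zeros and no vertical saddle connection. The widths of the cylinders must tend to $0$. Hence we can move the zeros horizontally by any fraction of the width, keeping the absolute periods fixed, without changing the limit. Rescale the width to $1$. Starting from the level $(1+x_*)/2$, move the zeros to distinct levels in $[x_*,1]$, including both endpoints. The levels in $(0,x_*)$ stay regular during this motion, so they stay connected.

At $x=x_*$ the level circle is pinched into two loops. The circle and both loops have positive $dy$-period, so their homology classes are primitive. The loops are therefore independent in homology. The same holds at $x=0$. A small change of the periods of $dy$ now gives the second property.

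Finally replace $y$ by $y/\sqrt\beta$ with $\beta$ near $1$. The Jacobi fields in question form the kernel of the Fredholm form
\begin{equation*}
\int\Big(|\nabla_x\xi|^2+\beta|\nabla_y\xi|^2-\la R(\xi,\gamma')\gamma',\xi\ra\Big)dx\,dy-\sum_i\int\la F_i,\II(X_i,X_i)\ra\,dy,
\end{equation*}
defined on fields satisfying the first condition in \eqref{eq:T}. An element of the kernel with $\nabla_y\xi=0$ is, by unique continuation, a Jacobi field of the polygon. So the derivative in $\beta$ is positive definite on the kernel modulo $\gamma'$. The resonant values of $\beta$ at $t=0$ are therefore isolated. Non-resonance is an open condition in $t$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glue}]
Fix $\omega$ as in Lemma \ref{lem:domain}, and write $z=x+iy$ on $\mathcal C$. Put $\kappa_i=\kappa+d_i$, $\lambda_i=\ell/(2\pi\kappa_i)$ and $\lambda=\lambda_k$. In genus at least two, let $\ell'$ and $\ell''$ be the lengths of one loop at $x=x_*$ and of one loop at $x=0$. We let $\kappa\to\infty$ through the integers for which $\kappa_k\ell'/\ell$ and $\kappa_1\ell''/\ell$ are both at distance at least $1/10$ from $\Z$. By equidistribution there are infinitely many.

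\medskip
\emph{Step 1: closing the polygon.} A vertex time and a vertex datum together give $2n$ parameters. We ask that the outgoing geodesic of the $i$th row, built with parameter $\lambda_i$, be the incoming geodesic of the next. This gives $2n$ equations for each side.

Fix the first vertex time. Omit one equation for the speed, which follows from the others because the rows preserve speed exactly. By Lemma \ref{lem:row} the resulting square system converges in $C^1$ to the system for polygons, of which $\gamma$ is a non-degenerate solution. So it has a solution converging to $\gamma$. Call the resulting piecewise geodesic $\gamma_\lambda$, and continue to write $x_i$ for its vertex times.

\medskip
\emph{Step 2: approximate solutions.} Let
\begin{equation*}
\varpi=(t,y_1,\dots,y_k)\in\mathcal D:=[-\eta,\eta]\times(\R/\ell\Z)^k,\qquad c_i=x_i+t+iy_i .
\end{equation*}
Near $x=x_i+t$ set $u_\varpi=U_i((z-c_i)/\lambda_i)$. Between two consecutive rows in $\mathcal C$, cut off the tails $V$ at distances between $r/2$ and $r$ from their rows, and continue by $\gamma_\lambda(x-t)$.

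Continue the tail of the last row along horizontal lines to $x=x_*+r_0$, for a small fixed $r_0$, and cut it off on $x_*+r_0/2\leq x\leq x_*+r_0$. This has to be modified near the zero $o$ on the level $x=x_*$. Take a coordinate $w$ there with $\omega=-d(w^2)$. The cylinder meets this chart in two sectors, with $z=z_1-w^2$ for $\Re w>0$ and $z=z_2-w^2$ for $\Re w<0$. We have $z_1-z_2=\pm i\ell'$ modulo $i\ell$. Each formula defines a tail $V^{(j)}$ near $o$, and we use
\begin{equation*}
\chi V^{(1)}+(1-\chi)V^{(2)},\qquad\chi=\chi(\lambda^{-1/2}\Re w),
\end{equation*}
where now $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Do the same for the first row at $x=0$, and put $u_\varpi=\gamma_\lambda(x-t)$ on the rest of $M$.

The family $u_\varpi$ is moderate and its tension is exponentially small. Its homology class is $\sum\kappa_i[S_i]$ and its energy tends to infinity. Note that $du_\varpi=0$ at every zero of $\omega$.

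\medskip
\emph{Step 3: the linearised problem.} The fields $Y_0=\partial_tu_\varpi$ and $Y_i=\partial_{y_i}u_\varpi$ have $J_{u_\varpi}Y_j$ negligible. Let $Z_j$ be $Y_j$ multiplied by a fixed non-negative bump function of $x-t$. For $j\geq1$ the bump equals $1$ near the $j$th row and is supported within $d/4$ of it. For $j=0$ it is supported midway between the first two rows. The diagonal entries of the matrix $\int\la Z_i,Y_j\ra$ have moderate inverses. Its entries with $j\geq1$ and $i\neq j$ are negligible.

Let $M'$ be $M$ with the bands of half-width $d/8$ around the rows removed. Suppose $\xi$ is moderate, is orthogonal to every $Z_j$, and satisfies
\begin{equation}\label{eq:linglobal}
J_{u_\varpi}\xi=f+\textstyle\sum\mu_jZ_j+\text{negligible},
\end{equation}
where $f$ vanishes within $d/2$ of the rows. We claim that, for any sequence of parameters $\varpi$,
\begin{enumerate}
\item[(a)] if $\|f\|_{L^1}$ is bounded then so is $\|\xi\|_{L^2(M')}$,
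\item[(b)] if $f=0$ then $\xi$ is negligible.
\end{enumerate}

Testing \eqref{eq:linglobal} with the $Y_j$ shows that $\mu_1,\dots,\mu_k$ are negligible, and that $|\mu_0|\leq C\|f\|_{L^1}$ up to a negligible term. Let $I=\|\xi\|_{L^2(M')}$. Suppose that along a subsequence $1/I$ is moderate and $\|f\|_{L^1}=o(I)$. By Lemma \ref{lem:linear} and elliptic regularity, a subsequence of $\xi/I$ converges strongly in $L^2(M')$ to a non-zero Jacobi field which satisfies \eqref{eq:T}. By non-resonance it is a multiple of $\gamma'$, which contradicts orthogonality to $Z_0$.

This proves (a), and shows that $I$ is negligible in case (b). Then (b) follows from the second part of Lemma \ref{lem:linear} and orthogonality to $Z_1,\dots,Z_k$.

\medskip
\emph{Step 4: reduction to $\mathcal D$.} Apply (b) to eigenfunctions of the Hessian of $E$ on the orthogonal complement of the $Z_j$. It shows that the inverse of this Hessian is bounded by a power of $1/\lambda$, uniformly in $\varpi$. By elliptic regularity the same holds in H\"older norms.

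The error is exponentially small, so the contraction principle gives an exponentially small critical point $\xi_\varpi$ of $E[\exp_{u_\varpi}\xi]$ subject to $\xi\perp Z_j$. It depends smoothly on $\varpi$, with negligible derivatives. Put
\begin{equation*}
\tilde u_\varpi=\exp_{u_\varpi}\xi_\varpi,\qquad W(\varpi)=E[\tilde u_\varpi].
\end{equation*}
The map $\tilde u_\varpi$ is harmonic outside the supports of the $Z_j$. The differential $dW$ is obtained by applying a negligible perturbation of the matrix $\int\la Z_i,Y_j\ra$ to the Lagrange multipliers. So $\tilde u_\varpi$ is harmonic whenever $\varpi$ is a critical point of $W$.

If $M$ is a torus then $W$ is independent of $t$, and we take a minimum. From now on assume that the genus is at least two.

\medskip
\emph{Step 5: the force exerted by the zeros of $\omega$.} For $\dot c\in\C$ let $\partial_{\dot c}$ be the derivative on $\mathcal D$ which moves every $c_i$ with velocity $\dot c$. Choose a cut-off function of $x$ with compact support in $\mathcal C$, equal to $1$ on a subcylinder containing the supports of the $Z_j$. The flow of $\dot c$ times this cut-off carries $\tilde u_\varpi$ to maps satisfying the constraints for the translated parameters. Hence $\partial_{\dot c}W$ equals the corresponding inner variation of the energy. Since $q(\tilde u_\varpi)$ is holomorphic outside the subcylinder, we get
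\begin{equation}\label{eq:force}
\partial_{\dot c}W=C_*\Re\Big(\dot c\sum_{\omega(o')=0}\operatorname{Res}_{o'}\frac{q(\tilde u_\varpi)}\omega\Big)
\end{equation}
with an absolute constant $C_*\neq0$.

Suppose $t\geq\eta/2$. With $A_+$ taken from the last row and parallel transported along $\gamma_\lambda$, put
\begin{equation*}
B=\lambda\big(e^{-z_1/\lambda}-e^{-z_2/\lambda}\big)e^{c_k/\lambda}A_+ .
\end{equation*}
By our choice of $\kappa$, the size of the tail on $x=x_*$ is comparable to $|B|=e^{-(d-t+o(1))/\lambda}$. Near $o$ the tension of $u_\varpi$ is
\begin{equation*}
f=[\Delta,\chi](V^{(1)}-V^{(2)}),
\end{equation*}
up to terms which are negligible after division by $|B|$. All other errors are also negligible after this division. Indeed the tail of the first row has size $e^{-(d+t+o(1))/\lambda}$ at $x=0$, and the cut-offs between rows are at distance at least $r/2=5d$.

By \eqref{eq:tail} we have, on the support of $f$,
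\begin{equation*}
V^{(1)}-V^{(2)}=\Re(Be^{w^2/\lambda})+o(|Be^{w^2/\lambda}|),
\end{equation*}
with the corresponding estimate for first derivatives. In the variable $\hat w=\lambda^{-1/2}w$ this has Gaussian decay along the strip $1\leq\Re\hat w\leq2$. So $\|f\|_{L^1}\leq C|B|$.

By Step 4, $\xi_\varpi/|B|$ is moderate, and it solves \eqref{eq:linglobal} with source $f/|B|$. Thus (a) gives $\|\xi_\varpi\|_{L^2(M')}\leq C|B|$. In a parallel frame the Jacobi operator of $\gamma_\lambda(x-t)$ is $-\Delta$ plus a bounded potential. It follows that $\nabla\xi_\varpi=O(|B|)$ at the zeros other than $o$. Near $o$ the field $\xi_\varpi$ differs from the logarithmic potential of $-f$ by $O(|B|)$ in $C^1$. By dominated convergence and Stokes' theorem,
\begin{align*}
\partial_w\xi_\varpi(o)&=\frac1{4\pi}\int\frac fw+O(|B|)
=\frac1{4\pi\sqrt\lambda}\Big(\int_{0<\Re\hat w<3}\frac{\Delta\big(\chi\Re(Be^{\hat w^2})\big)}{\hat w}+o(|B|)\Big)\\
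&=\frac1{4\pi\sqrt\lambda}\Big(\frac2i\int_{\Re\hat w=3}Be^{\hat w^2}d\hat w+o(|B|)\Big)=\frac{B+o(|B|)}{2\sqrt{\pi\lambda}} .
\end{align*}

As $\la A_+,A_+\ra=|F_k|^2+o(1)$, the number $|\la B,B\ra|$ is comparable to $|B|^2$. So the residue at $o$ is $-(1+o(1))\la B,B\ra/(8\pi\lambda)$, and the other residues are $O(|B|^2)$. From \eqref{eq:force}, and the same argument at $x=0$, we obtain
\begin{equation}\label{eq:ends}
\partial_{\dot c}W=\begin{cases}\Re\big(\dot c\,b_+e^{2c_k/\lambda_k}(1+o(1))\big)&\text{if }t\geq\eta/2,\\ \Re\big(\dot c\,b_-e^{-2c_1/\lambda_1}(1+o(1))\big)&\text{if }t\leq-\eta/2.\end{cases}
\end{equation}
The errors are uniform, and the complex numbers $b_\pm\neq0$ do not depend on $\varpi$.

\medskip
\emph{Step 6: a critical point of $W$.} We use Wa\.zewski's argument \cite{Waz}. Fix a large $\kappa$ and suppose $W$ has no critical point. By \eqref{eq:ends}, $W$ strictly decreases along the field $\dot c=-\overline{b_+e^{2c_k/\lambda_k}}$ when $t\geq\eta/2$, and along the analogous field when $t\leq-\eta/2$. Patch these with $-\nabla W$ to get a field on $\mathcal D$ which strictly decreases $W$ and equals the explicit fields near $|t|=\eta$. By compactness every orbit reaches $|t|=\eta$.

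Near $t=\eta$ the flow preserves $\Im(b_+e^{2c_k/\lambda_k})$. So at any point where $\dot t=0$, the function $t$ has a strict local minimum along the orbit. An orbit coming from the interior therefore meets $t=\eta$ transversally. The same holds at $t=-\eta$.

The side through which an orbit leaves is thus a locally constant function on the connected set $\{|t|<\eta\}$. But both sides occur, since on each the field points outwards somewhere. This contradiction gives a critical point, and hence the required harmonic map.

\medskip
\emph{Step 7: openness.} Keep $\kappa$ fixed. The constrained critical points $\xi_\varpi$ are non-degenerate and $\mathcal D$ is compact. So they persist under a small change of $g$, and $W$ changes little in $C^1$. Step 6 uses only strict inequalities for $dW$, so it still applies. On a torus a nearby metric is conformal to a nearby flat one, so the argument in Step 4 still applies. Since the conformal structures in Lemma \ref{lem:domain} are dense, this completes the proof.
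\end{proof}

\section{Proof of the existence result}

It remains to find spheres and a polygon. We first recall Moore's bumpy metric theorem. A non-constant harmonic sphere is a branched cover of a \emph{prime} minimal sphere or projective plane, that is, one which is not itself a non-trivial branched cover \cite{GOR}.

\begin{lemma}[\cite{Moore,MooreBook}]\label{lem:moore}
For a generic metric on a closed manifold of dimension at least five, every prime harmonic sphere is non-degenerate.
\end{lemma}

The area Jacobi operator $J^\perp$ of a non-degenerate sphere is invertible. Indeed, reparametrising a normal Jacobi deformation conformally gives a Jacobi field of the energy with the same normal part. This lets us move spheres without disturbing given geodesics.

\begin{lemma}\label{lem:jets}
Consider finitely many distinct prime non-degenerate spheres, and a finite union $\Gamma$ of geodesic segments. Mark finitely many distinct points in the domains of the spheres. Then any small change of the normal positions and the tangent planes at these points is produced by a small change of the metric. This change depends smoothly on the data and vanishes on a fixed neighbourhood of $\Gamma$. It leaves fixed each sphere whose data are unchanged.
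\end{lemma}

\begin{proof}
By unique continuation, each sphere passes as a single embedded disc through some ball which misses $\Gamma$, the marked points and the other spheres. Make a conformal change in this ball, with factor equal to $1$ on the disc. To first order this moves the sphere by $(J^\perp)^{-1}f$, where $f$ is an arbitrary normal field supported in the disc.

We claim that the map sending $f$ to the $1$-jets of $(J^\perp)^{-1}f$ at the marked points is onto. Otherwise there is a non-zero distribution $T$ of order at most one, supported at these points, such that $(J^\perp)^{-1}T$ vanishes on the disc. By unique continuation $(J^\perp)^{-1}T$ is then supported at the marked points. So $T$ is zero or has order at least two, a contradiction. The implicit function theorem now gives the result.
\end{proof}

\begin{lemma}\label{lem:polygon}
Let $N$ be closed and simply connected, with $n\geq5$ and $\pi_2(N)\neq0$. Let $S_1,\dots,S_k$, with $k\geq1$, be disjoint embedded non-degenerate spheres. After an arbitrarily small change of the metric, there is an oblique polygon on the continuations of these spheres whose double cover is non-degenerate.
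\end{lemma}

\begin{proof}
We first find some polygon. If $k\geq3$ we minimise $\mathcal L$. If $k=1$, the space of loops based on $S_1$ fibres over $S_1$ with fibre $\Omega N$, and $\pi_1(\Omega N)=\pi_2(N)\neq0$. So it does not deform into the constant loops, and min-max for the energy gives a polygon.

If $k=2$ we need a polygon which does not retrace itself. Let $\mathcal Q$ be the space of paths from $S_1$ to $S_2$. Then $\mathcal L$ is defined on the space $\mathcal B$ of pairs of such paths with common endpoints, which contains $\mathcal Q$ as the diagonal. The space $\mathcal B$ fibres over $\mathcal Q$ with fibre $\Omega N$, and the diagonal is a section. So some loop in $\mathcal B$ cannot be deformed into $\mathcal Q$.

Suppose that every critical point of $\mathcal L$ is diagonal and has non-conjugate endpoints. Pass to the usual finite dimensional model of a sublevel set, and perturb the length on $\mathcal Q$ to a Morse function. The Hessian normal to the diagonal is non-degenerate, so all critical points remain diagonal. This normal Hessian is the restriction of the Hessian along the diagonal to variations with fixed endpoints. Critical points of index at most one therefore have normal index zero, and their unstable manifolds lie in $\mathcal Q$. Then every loop deforms into $\mathcal Q$, a contradiction.

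So either there is a non-diagonal polygon, or there is a diagonal one with conjugate endpoints. In the second case we use that the exponential map is not injective in any neighbourhood of a conjugate vector \cite{Warner}. This gives two distinct nearby geodesics with common endpoints. By Lemma \ref{lem:jets} we can move the spheres through these endpoints, with tangent planes orthogonal to the jumps in velocity. We again have a non-diagonal polygon.

We now improve the polygon in four steps. Each gain is preserved by the later, smaller perturbations.

\emph{(i) No side is tangent to a sphere at a vertex.} Tangency can only occur when $F_i=0$. In that case we may tilt the tangent plane freely by Lemma \ref{lem:jets}.

\emph{(ii) The polygon can be made non-degenerate without moving it.} Let $\Gamma$ be its image. By (i), each side has a point off the spheres near which $\Gamma$ is a single arc. Multiply $h$ by $(1+\beta\rho)^2$, where $\rho$ is $\operatorname{dist}(\cdot,\Gamma)^2$ times a sum of small bump functions at these points. This adds $\beta$ times a non-negative form to the Hessian of $\mathcal L$.

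A null vector on which this form vanishes has zero normal part on every side, so it is zero by (i). Hence the Hessian is non-degenerate for small $\beta>0$. The same argument applies to the double cover, and to the curve obtained by forgetting a vertex with $F_i=0$. It also makes the endpoints non-conjugate on any finite collection of subarcs of the sides which start at vertices.

\emph{(iii) Every $F_i$ can be made non-zero.} Suppose $F_i=0$, and apply (ii). Use Lemma \ref{lem:jets} to move only $S_i$, in a direction outside $TS_i+\R\gamma'(x_i)$. The polygon persists, and its $i$th vertex leaves the arc of $\gamma$ around $x_i$. If the new $F_i$ were zero, forgetting this vertex would give a polygon on the other spheres, or a closed geodesic if $k=1$. That problem is unchanged and non-degenerate, so the curve would still be $\gamma$. This is a contradiction.

\emph{(iv) Every vertex can be made oblique.} Apply (ii). We may now move the vertices freely and join them by geodesics. As all $F_j\neq0$, Lemma \ref{lem:jets} then restores a polygon, for any choice of nearby planes orthogonal to the new $F_j$. The vector $v_i^++v_i^-$ is orthogonal to $F_i$. If it is non-zero, we can choose the $i$th plane not orthogonal to it, and the vertex is oblique.

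It remains to remove the coincidence $v_i^+=-v_i^-$. For $k=1$ it cannot occur, because a geodesic cannot retrace itself. For $k\geq3$ we move the next vertex, which changes $v_i^+$ and not $v_i^-$. For $k=2$ the coincidence means that the longer side consists of the shorter side followed by a geodesic loop at the other vertex. By (ii) this loop is isolated among loops at that point. Moving the $i$th vertex changes the direction in which the shorter side arrives there, which removes the coincidence.

A final application of (ii), to the double cover, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $N$ is simply connected, $u\mapsto u_*[M]$ identifies $[M,N]$ with $H_2(N;\Z)=\pi_2(N)$. If this group is trivial, we compose a closed geodesic with harmonic maps $M\to\R/\Z$ of large energy. So assume that it is non-trivial.

Consider the set of metrics $h$ for which there are non-degenerate spheres $S_1,\dots,S_k$ generating $H_2(N;\Z)$, and an oblique polygon on them with non-degenerate double cover. By the implicit function theorem this set is open.

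To see that it is dense, start from a metric as in Lemma \ref{lem:moore}. A sphere which factors through a projective plane is trivial in homology. So by Theorem \ref{thm:SU}, finitely many distinct prime non-degenerate spheres generate. This property survives smoothing of the metric. By Lemma \ref{lem:jets} and compactness, there is a finite dimensional family of metrics which moves the two sheets independently at every intersection or self-intersection. As $n\geq5$, Sard's theorem makes the spheres embedded and disjoint. Lemma \ref{lem:polygon} now gives density.

Take $h$ in this set, and a class $\sum d_i[S_i]$. Regard the double cover as a polygon on
\begin{equation*}
S_1,\dots,S_k,\bar S_1,\dots,\bar S_k,\qquad\bar S_i(w)=S_i(\bar w).
\end{equation*}
Apply Theorem \ref{thm:glue} with the integers $d_1,\dots,d_k,0,\dots,0$. For an open and dense set of $g$ we obtain a harmonic map of energy greater than $\Lambda$ in the class
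\begin{equation*}
\sum_i(\kappa+d_i)[S_i]-\kappa\sum_i[S_i]=\sum_id_i[S_i].
\end{equation*}
Intersecting these sets over all classes and all integers $\Lambda$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:eps}]
First suppose that $\pi_2(N)\neq0$. Fix $g$ and $\kappa$ as in Step 7 of the proof of Theorem \ref{thm:glue}. On a torus let $t$ run over $\R/\Z$, so that $\mathcal D$ is a closed manifold.

The Euler--Lagrange operator of $E_\varepsilon$ is $-\T(u)+\varepsilon(\Delta^2u)^\top$. For large $j$ use the norm $\|\xi\|_\varepsilon=\|\xi\|_{W^{j+2,2}}+\varepsilon\|\xi\|_{W^{j+4,2}}$. The linearisation $J_\varepsilon$ at $\tilde u_\varpi$ differs from $-\Delta+\varepsilon\Delta^2$ by an operator of order one plus $\varepsilon$ times an operator of order three. Since $\varepsilon\|\xi\|_{W^{j+3,2}}\leq C\sqrt\varepsilon\|\xi\|_\varepsilon$, we have
\begin{equation*}
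\|\xi\|_\varepsilon\leq C(\|J_\varepsilon\xi\|_{W^{j,2}}+\|\xi\|_{L^2}).
\end{equation*}
By compactness and non-degeneracy at $\varepsilon=0$, the constrained linearisation is invertible uniformly for small $\varepsilon$. The nonlinear terms are uniformly bounded in these norms and the error is $O(\varepsilon)$.

So the constrained critical points persist and converge smoothly to $\tilde u_\varpi$. The reduced function converges to $W$ in $C^1$. It has a critical point by Step 6, or on a torus by compactness. This gives $u_\varepsilon$, and compactness of $\mathcal D$ gives the convergence. For $E_\alpha$ the argument is the same, using the ordinary implicit function theorem.

If $\pi_2(N)=0$, take the open and dense set of $h$ which have a non-degenerate closed geodesic $\gamma$. Let $x:M\to\R/\Z$ be harmonic, with primitive class and large energy. The stretching argument in Lemma \ref{lem:domain} shows that the circle of maps $\gamma(x-t)$ is a non-degenerate critical manifold for an open and dense set of $g$. The same reduction then applies with $\mathcal D=\R/\Z$.
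\end{proof}

\end{document}
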